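# Beyond Littlewood's bounds for almost all prime moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under the Generalized Riemann Hypothesis (GRH), Littlewood's method gives $|L(1,\chi)|\le(2+o(1))e^\gamma\log\log q$ and $\log L(\sigma,\chi)\ll(\log q)^{2-2\sigma}$. We improve both bounds for almost all primes $q$, simultaneously for every non-principal character modulo $q$. The constant $2$ becomes $15/8$, unconditionally. The exponent $2-2\sigma$ is lowered, unconditionally for $4/5<\sigma<1$ and under GRH for $1/2<\sigma<1$. The main tool is a new large sieve inequality which passes the square-root barrier for non-quadratic characters. We also extend Lamzouri's distribution law up to the scale of the conjectured maximum, for almost all primes $q$.

## 1. Introduction

### Known results

Let $\chi$ be a non-principal character modulo $q$. GRH gives [MV, Theorem 13.7]
$$\sum_{p\le x}\chi(p)\ll x^{1/2}\log(qx).\tag{1}$$
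This says nothing about the primes below $(\log q)^2$. Estimating those primes trivially leads to Littlewood's bounds [Li]
$$|L(1,\chi)|\le(2+o(1))e^\gamma\log\log q,\qquad |L(1,\chi)|^{-1}\le(2+o(1))\frac{6e^\gamma}{\pi^2}\log\log q,\tag{2}$$
and, for fixed $1/2<\sigma<1$, to
$$|\log L(\sigma,\chi)|\le(\log q)^{2-2\sigma+o(1)}.\tag{3}$$

The constant $2$ in (2) is expected to be $1$; see [GS]. By analogy with Montgomery's conjecture for $\zeta$ [M2], the maximum of $\log|L(\sigma,\chi)|$ should have order $(\log q)^{1-\sigma}(\log\log q)^{-\sigma}$. Values of this size occur for every large prime $q$ [AMMP]. Whether the upper bound or the lower bound is the truth is the question that motivates Lamzouri's paper [La].

To my knowledge, neither the constant in (2) nor the exponent in (3) has been lowered, even under GRH and even for almost all moduli. Averaging meets the same threshold as GRH. A result essentially due to Elliott [GS, Proposition 2.2] approximates $L(1,\chi)$ by its Euler product over $p\le(\log Q)^A$, for all but $Q^{2/A+o(1)}$ primitive characters of conductor at most $Q$. This leaves most moduli free of exceptions only when $A>2$. The zero-free half-plane recently announced in [O1] is weaker than GRH, and we do not use it.

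### New results

A set of primes is *sparse* if it has $O(X^{1-c})$ elements up to $X$, for some $c>0$. *Almost all primes* means all primes outside a sparse set, which may depend on the fixed parameters.

**Theorem 1.** Fix $\varepsilon>0$, and in (b) and (c) fix $\sigma$. For almost all primes $q$, every non-principal character $\chi$ modulo $q$ satisfies the following.

(a) We have
$$|L(1,\chi)|\le\Big(\frac{15}8+\varepsilon\Big)e^\gamma\log\log q,\qquad |L(1,\chi)|^{-1}\le\Big(\frac{15}8+\varepsilon\Big)\frac{6e^\gamma}{\pi^2}\log\log q.$$

(b) If $4/5<\sigma<1$, then
$$|\log L(\sigma,\chi)|\le(\log q)^{2-2\sigma-\kappa+\varepsilon},\qquad \kappa=\min\Big\{\frac{1-\sigma}8,\ \frac{4\sigma-3}{208}\Big\}.$$

(c) Under GRH, the same bound holds for $1/2<\sigma<1$ with
$$\kappa=\min\Big\{\frac{1-\sigma}8,\ \frac{2\sigma-1}{224}\Big\}.$$

Only (c) is conditional. The theorem rests on cancellation over primes in a range that (1) does not reach.

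**Theorem 2.** Fix $\eta>0$ and $B\ge1$. For almost all primes $q$, all non-principal $\chi$ modulo $q$, and all $2\le x\le(\log q)^B$,
$$\Big|\sum_{p\le x}\chi(p)\Big|\le x^{29/30}(\log q)^{1/16+\eta}.$$

In particular, for almost all primes $q$, the primes up to $(\log q)^{15/8+\varepsilon}$ and their inverses define an expander Cayley graph on $(\mathbb Z/q\mathbb Z)^\times$. Under GRH this was known with exponent $2+\varepsilon$ [JMV].

The main new tool is the following inequality.

**Theorem 3.** Let $Q\ge2$ and $N\ge 1$, and let $\mathcal Q$ be a set of primes in $(Q,2Q]$. For each $q\in\mathcal Q$ choose any character $\chi_q$ modulo $q$ whose square is non-principal. For a quadruple $\omega=(q_1,q_2,q_3,q_4)$ of distinct elements of $\mathcal Q$, put
$$\chi_\omega^+=\chi_{q_1}\chi_{q_2}\chi_{q_3}\chi_{q_4},\qquad \chi_\omega^-=\chi_{q_1}\chi_{q_2}\overline{\chi_{q_3}\chi_{q_4}}.$$
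Then, for all complex sequences $(a_n)_{n\le N}$ and $(b_n)_{n\le N}$,
$$\sum_\omega\Big|\sum_{n\le N}a_n\chi^+_\omega(n)\Big|^2\Big|\sum_{n\le N}b_n\chi^-_\omega(n)\Big|^2\ll_\varepsilon\big(N+Q^{15/2+\varepsilon}\big)\big(\|a\|_2^2\|b\|_1^2+\|a\|_1^2\|b\|_2^2\big).$$

The classical large sieve gives this with $Q^8$ in place of $Q^{15/2+\varepsilon}$. Theorem 3 is false for quadratic characters: take $N=Q^{15/2}$ and let $a=b$ be the indicator of the squares.

One consequence is an inverse theorem for the large sieve which applies a fixed power below the square-root size.

**Theorem 4.** Fix $0<\eta<1/2$. Let $S\subset\{1,\dots,N\}$ have $|S|\ge N^{7/15+\eta}$, and put $Q=N^{2/15}$. For all but $O_\eta(Q^{1-\eta})$ primes $q\in(Q,2Q]$, every character $\chi$ modulo $q$ of order greater than $2$ satisfies
$$\Big|\sum_{s\in S}\chi(s)\Big|\le|S|(\log N)^{-1/9}.$$

The squares show that order $2$ must be excluded. The cubes show that $7/15$ cannot be replaced by a number below $1/3$. For inverse questions at the square-root size, see [GH, CMPY, O2].

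Our last result concerns the other side of Montgomery's conjecture. With $I_0$ the modified Bessel function, put
$$G=\int_0^\infty\frac{\log I_0(u)}{u^{1+1/\sigma}}\,du,\qquad A_1=(1-\sigma)\Big(\frac{\sigma^2}{(1-\sigma)G}\Big)^{\frac\sigma{1-\sigma}},\qquad K(\tau)=\tau^{\frac1{1-\sigma}}(\log\tau)^{\frac\sigma{1-\sigma}}.$$

**Theorem 5.** Fix $1/2<\sigma<1$. There is a sparse set of primes with the following property. Suppose that $q\to\infty$ through primes outside it, and that $\tau\to\infty$ with
$$\tau=o\big((\log q)^{1-\sigma}(\log\log q)^{-\sigma}\big).$$
Then, for either sign, the proportion of characters modulo $q$ with $\pm\log|L(\sigma,\chi)|>\tau$ is $\exp(-(A_1+o(1))K(\tau))$.

Lamzouri [La, Theorem 4.5] proved this law for all primes $q$ in the shorter range $\tau\le c(\log q)^{1-\sigma}/\log\log q$.

These results do not prove the conjectured upper bounds, and they give no improvement for a prescribed modulus or for $\zeta$. They show that, for almost all prime moduli, the bounds furnished by GRH are not the truth.

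### The method

Suppose that nearly all primes $q\asymp Q$ carry a character which is biased on one set of $N^\alpha$ integers up to $N$. Products of four such characters give about $Q^4$ biased characters of conductor $\asymp Q^4$. Up to small losses, the large sieve then gives $Q^4N^\alpha\ll N+Q^8$, which can be contradictory only for $\alpha>1/2$. The integers composed of primes up to $(\log N)^A$ have $\alpha=1-1/A$. Thus $A=2$ is exactly the square-root barrier. Replacing $Q^8$ by $Q^{15/2}$ gives $\alpha>7/15$, that is, $A>15/8$.

To prove Theorem 3, we show that a Dirichlet polynomial evaluated at $\chi^\pm_\omega$ is close to the Gauss sum of $\chi_\omega^\pm$ times a short combination of product functions of $q_1,\dots,q_4$. The product of the two Gauss sums contains the factor $(\chi_{q_1}\chi_{q_2})^2(q_3q_4)$, which correlates poorly with every product function. So the two polynomials cannot often be large together.

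The idea of excluding characters of order greater than $2$ through a one-sided factor $\chi_q^2(r)$ was suggested by [O2]. That paper treats sets of size $N^{1/2}(\log N)^{O(1)}$ by iterated Cauchy–Schwarz. Lemma 7 below is in the spirit of dense model theorems [Go]. Lemma 8 is a variational form of correlation rounding [RT]. The divisor count in Section 6 is the one used in [EM].

## 2. Proof of Theorem 3

We may assume that $Q$ is large and, by enlarging $N$, that $N\ge Q^{15/2}$. Partition $\mathcal Q$ at random into four classes. A given quadruple has its $i$th entry in the $i$th class for all $i$ with probability $4^{-4}$. It therefore suffices to bound the sum over
$$\Omega=\mathcal Q_1\times\mathcal Q_2\times\mathcal Q_3\times\mathcal Q_4,$$
where the $\mathcal Q_i$ are disjoint subsets of $\mathcal Q$. Write $m=q_1q_2q_3q_4$. Both $\chi_\omega^\pm$ are primitive modulo $m$, and $Q^4\le m\le16Q^4$.

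A *product function* on $\Omega$ is a function $f_1(q_1)f_2(q_2)f_3(q_3)f_4(q_4)$ with all $|f_i|\le1$. Let $\|F\|_*$ be the infimum of $\sum|c_j|$ over all representations $F=\sum c_jF_j$ with product functions $F_j$. This is a norm on the finite-dimensional space $\mathbb C^\Omega$, and
$$\|F\|_\infty\le\|F\|_*=\|\overline F\|_*,\qquad\|FF'\|_*\le\|F\|_*\|F'\|_*.$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ use counting measure.

Write $e(x)=e^{2\pi ix}$. For a primitive character $\chi$ modulo $d$, let $g(\chi)=d^{-1/2}\sum_{x\bmod d}\chi(x)e(x/d)$. Then $|g(\chi)|=1$ and
$$g(\chi)g(\overline\chi)=\chi(-1),\qquad g(\chi\chi')=\chi(d')\chi'(d)g(\chi)g(\chi'),\tag{4}$$
where $\chi'$ is primitive modulo $d'$ and $(d,d')=1$.

We use Young's large sieve for rationals [Y, Theorem 1.3]:
$$\sum_{d\le X}\ \sum_{\substack{\chi\bmod d\\ \text{primitive}}}\Big|\sum_{\substack{rs\le Y\\(r,s)=1}}\alpha_{r,s}\chi(r)\overline\chi(s)\Big|^2\ll_\varepsilon(X^2+Y)^{1+\varepsilon}\sum_{r,s}|\alpha_{r,s}|^2.\tag{5}$$

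**Lemma 6.** For every $F\in\mathbb C^\Omega$,
$$\sum_{\omega\in\Omega}g(\chi_\omega^+)g(\chi_\omega^-)F(\omega)\ll_\varepsilon Q^{3+\varepsilon}\|F\|_*.$$

*Proof.* We may assume that $F$ is a product function. Put $\psi_q=\chi_q^2$, which is primitive by hypothesis. By (4),
$$g(\chi^+_\omega)=\prod_{i=1}^4g(\chi_{q_i})\chi_{q_i}(m/q_i).$$
The formula for $g(\chi_\omega^-)$ is the same with $\chi_{q_3},\chi_{q_4}$ replaced by their conjugates. Hence
$$g(\chi_\omega^+)g(\chi_\omega^-)=\theta(q_1,q_2)\,\chi_{q_3}(-1)\chi_{q_4}(-1)\,(\psi_{q_1}\psi_{q_2})(q_3q_4),$$
where $|\theta(q_1,q_2)|=1$. The sum to be estimated is therefore at most
$$\sum_{q_1,q_2}|P_3(q_1,q_2)P_4(q_1,q_2)|,\qquad P_j(q_1,q_2)=\sum_{r\in\mathcal Q_j}\beta_j(r)\psi_{q_1}(r)\psi_{q_2}(r),$$
for some $|\beta_j|\le1$.

For $i=1,2$ put $H_i(r,s)=\sum_{q\in\mathcal Q_i}\psi_q(r)\overline{\psi_q}(s)$. Opening the square gives
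$$\sum_{q_1,q_2}|P_j(q_1,q_2)|^2\le\sum_{r,s\in\mathcal Q_j}|H_1(r,s)H_2(r,s)|.$$
The terms $r=s$ contribute $O(Q^3)$. Distinct primes are coprime, so the dual of (5), with $X=2Q$ and $Y=4Q^2$, gives
$$\sum_{r\ne s}|H_i(r,s)|^2\ll Q^{2+\varepsilon}|\mathcal Q_i|\ll Q^{3+\varepsilon}.$$
Two applications of Cauchy–Schwarz finish the proof. ∎

**Lemma 7.** Fix a sign, write $\chi_\omega=\chi_\omega^\pm$, and let $v(\omega)=\sum_{n\le N}a_n\chi_\omega(n)$. There are $u,E\in\mathbb C^\Omega$ such that
$$v(\omega)=g(\chi_\omega)u(\omega)+E(\omega),\qquad\|u\|_*\ll Q^6N^{-1/2}\|a\|_2,\qquad\|E\|_2\ll N^{1/2}\|a\|_2.$$

*Proof.* Fix a Schwartz function $W\ge0$ with $W\ge1$ on $[0,1]$ and $\widehat W$ supported in $[-1,1]$. Define $U:\ell^2(\mathbb Z)\to\mathbb C^\Omega$ by
$$(Ux)(\omega)=\sum_nW(n/N)^{1/2}\chi_\omega(n)x_n.$$
Then $v=Ux$ for some $x$ with $\|x\|_2\le\|a\|_2$. Put $c=(UU^*+NI)^{-1}v$. The singular values of $(UU^*+NI)^{-1}U$ have the form $t/(t^2+N)\le\frac12N^{-1/2}$. Thus
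$$\|c\|_2\le N^{-1/2}\|a\|_2,\qquad\|c\|_1\ll Q^2N^{-1/2}\|a\|_2.\tag{6}$$

The matrix $UU^*$ has entries $\sum_nW(n/N)\chi_\omega(n)\overline{\chi_{\omega'}}(n)$. Write it as $\Delta+M$, where $\Delta$ is its diagonal part. The entries of $\Delta$ are $O(N)$. Then
$$v=Mc+E,\qquad E=(\Delta+NI)c,$$
and $E$ satisfies the required bound. Put $u(\omega)=\overline{g(\chi_\omega)}(Mc)(\omega)$. By (6), it remains to show that, for each fixed $\omega'$,
$$\big\|\,\omega\mapsto\overline{g(\chi_\omega)}M(\omega,\omega')\,\big\|_*\ll Q^4.\tag{7}$$

Let $m'$ be the modulus attached to $\omega'$. For any character $\xi$ modulo $d$, Poisson summation gives
$$\sum_nW(n/N)\xi(n)=\frac Nd\sum_{h\in\mathbb Z}\widehat W\Big(\frac{hN}d\Big)\sum_{x\bmod d}\xi(x)e(hx/d).\tag{8}$$
If $(m,m')=1$, then $\chi_\omega\overline{\chi_{\omega'}}$ is primitive modulo $mm'$. So (4) and (8) give
$$\overline{g(\chi_\omega)}M(\omega,\omega')=\frac{N\,g(\overline{\chi_{\omega'}})}{\sqrt{mm'}}\,\chi_\omega(m')\,\overline{\chi_{\omega'}}(m)\sum_{0<|h|\le256Q^8/N}\overline{\chi_\omega}(h)\chi_{\omega'}(h)\widehat W\Big(\frac{hN}{mm'}\Big).\tag{9}$$

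Formula (9) also holds when $(m,m')>1$, because both sides vanish. On the right, $\chi_\omega(m')=0$. On the left, $M(\omega,\omega)=0$ by definition. If $\omega\ne\omega'$, some prime divides $m$ but not $m'$. Then $\chi_\omega\overline{\chi_{\omega'}}$ is a non-principal character modulo $\operatorname{lcm}(m,m')\le(2Q)^7<N$, and (8) vanishes.

As functions of $\omega$, each of
$$Q^2m^{-1/2},\qquad\chi_\omega(m'),\qquad\overline{\chi_{\omega'}}(m),\qquad\overline{\chi_\omega}(h)$$
is a product function.

To treat the weight, put $y=hN/(Q^4m')$, so that $|y|\le256$. Fix a smooth compactly supported $\phi$ equal to $1$ on $[0,\log16]$. The Fourier transform of $t\mapsto\phi(t)\widehat W(ye^{-t})$ has $L^1$ norm $O(1)$, uniformly in $y$. Fourier inversion at $t=\log(m/Q^4)$ expresses $\widehat W(hN/(mm'))$ as an integral of the product functions $(m/Q^4)^{i\lambda}$, $\lambda\in\mathbb R$. So this weight has $\|\cdot\|_*\ll1$.

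Consequently (9) has $\|\cdot\|_*\ll(N/Q^4)(Q^8/N)=Q^4$. This proves (7). ∎

*Completion of the proof.* By homogeneity assume $\|a\|_1=\|b\|_1=1$, and put $s^2=\|a\|_2^2+\|b\|_2^2$. Let
$$v_+(\omega)=\sum_na_n\chi^+_\omega(n),\qquad v_-(\omega)=\sum_nb_n\chi_\omega^-(n),\qquad J=\sum_{\omega\in\Omega}|v_+v_-|^2.$$
Then $\|v_\pm\|_\infty\le\|v_\pm\|_*\le1$. Lemma 7 gives $v_\pm=g(\chi^\pm_\omega)u_\pm+E_\pm$, and hence
$$v_+v_-=g(\chi_\omega^+)g(\chi_\omega^-)u_+u_-+v_+E_-+v_-E_+-E_+E_-.$$

Multiply by $\overline{v_+v_-}$ and sum over $\Omega$. Apply Lemma 6 to the first term, with $F=u_+u_-\overline{v_+v_-}$, and apply Cauchy–Schwarz to the others. This gives
$$J\ll Q^{3+\varepsilon}\frac{Q^{12}}Ns^2+J^{1/2}N^{1/2}s+Ns^2.$$
Therefore $J\ll(N+Q^{15+\varepsilon}/N)s^2$. Since $N\ge Q^{15/2}$, Theorem 3 follows. ∎

## 3. From biased characters to biased quadruples

To apply Theorem 3, we need $\chi_\omega^+$ and $\chi_\omega^-$ to be biased for the same quadruples $\omega$. The next lemma arranges this.

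For a finite set $S$, give $\mathbb C^S$ the inner product $\langle x,y\rangle=|S|^{-1}\sum_sx(s)\overline{y(s)}$, with norm $\|\cdot\|$. Products of vectors are pointwise.

**Lemma 8.** Let $0<\delta\le1$ and $D=\exp(256\delta^{-8})$. Let $(x_q)_{q\in\mathcal Q}$ be a family of $R\ge24D$ vectors in $\mathbb C^S$, with entries of modulus at most $1$. Suppose that every convex combination of them has norm at least $\delta$. Then there are unit vectors $y^+,y^-$ such that at least $\frac14(R/D)^4$ quadruples of distinct indices satisfy both
$$|\langle x_{q_1}x_{q_2}x_{q_3}x_{q_4},y^+\rangle|\ge\frac{\delta^4}2\quad\text{and}\quad|\langle x_{q_1}x_{q_2}\overline{x_{q_3}x_{q_4}},y^-\rangle|\ge\frac{\delta^4}2.\tag{10}$$

*Proof.* Put $T=64\delta^{-8}$. Choose a probability distribution $\rho$ on $\mathcal Q$ which maximizes
$$T\Big\|\sum_q\rho(q)x_q\Big\|^2-\sum_q\rho(q)\log\rho(q).$$
It has full support. Indeed, moving a small mass $t$ to an index of mass zero would change this quantity by $t\log(1/t)+O(t)>0$.

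Write $\mathbb E$ for expectation under $\rho$, and put $\mu=\mathbb Ex_q$. Then $\delta\le\|\mu\|\le1$. The first-order condition says that $\log\rho(q)-2T\operatorname{Re}\langle x_q,\mu\rangle$ is constant. Hence
$$\rho(q)\le e^{4T}/R=D/R\qquad(q\in\mathcal Q).\tag{11}$$

For real $\varphi$ with $\mathbb E\varphi=0$, the second-order condition along $\rho(1+t\varphi)$ is
$$2T\,\|\mathbb E\,\varphi(q)x_q\|^2\le\mathbb E\varphi^2.$$
Given $y\in\mathbb C^S$, take $\varphi(q)=\operatorname{Re}\langle x_q-\mu,y\rangle$. Then
$$\mathbb E\varphi^2=\operatorname{Re}\langle\mathbb E\,\varphi(q)x_q,y\rangle\le\Big(\frac{\mathbb E\varphi^2}{2T}\Big)^{1/2}\|y\|,$$
so $\mathbb E\varphi^2\le\|y\|^2/(2T)$. Adding the same bound for $iy$ gives
$$\mathbb E|\langle x_q-\mu,y\rangle|^2\le\|y\|^2/T.\tag{12}$$
By conjugation, (12) also holds with $\overline{x_q}-\overline\mu$ in place of $x_q-\mu$.

Now sample $q_1,\dots,q_4$ independently from $\rho$. Let $X=\xi_1\xi_2\xi_3\xi_4$ be either product in (10), where $\xi_i$ is $x_{q_i}$ or its conjugate. Pointwise $|\mathbb EX|=|\mu|^4$, so Hölder's inequality gives $\|\mathbb EX\|\ge\delta^4$. Take $y=\mathbb EX/\|\mathbb EX\|$. We have
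$$\langle X-\mathbb EX,y\rangle=\sum_{i=1}^4\Big\langle(\xi_i-\mathbb E\xi_i)\prod_{j<i}\xi_j\prod_{j>i}\mathbb E\xi_j,\ y\Big\rangle.$$

The four summands are martingale differences. Each has mean square at most $1/T$, by (12) applied conditionally on the earlier indices. Thus $\langle X,y\rangle$ has mean at least $\delta^4$ and variance at most $4/T$. By Chebyshev's inequality, each condition in (10) fails with probability at most $16/(T\delta^8)=1/4$.

By (11), two indices coincide with probability at most $6D/R\le1/4$. The desired quadruples therefore have total probability at least $1/4$. Each has probability at most $(D/R)^4$, and the lemma follows. ∎

**Proposition 9.** Let $S$ be a finite nonempty set of positive integers, and let $k\ge1$ be an integer with $(\max S)^k\le Q^{15/2}$. Suppose that each integer has at most $\nu$ representations as an ordered product of $k$ elements of $S$. For $0<\delta\le1$, let $R$ be the number of primes $q\in(Q,2Q]$ having a character $\chi_q$ of order greater than $2$ with
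$$\Big|\sum_{s\in S}\chi_q(s)\Big|\ge\delta|S|.$$
Then
$$R\ll_\varepsilon\exp(256\delta^{-8})\Big(1+Q^{15/8+\varepsilon}(2\delta^{-4})^k\nu^{1/4}|S|^{-k/4}\Big).$$

*Proof.* With $D$ as in Lemma 8, we may assume that $R\ge24D$. Choose $|\theta_q|=1$ so that $x_q=\theta_q\chi_q|_S$ satisfies $\langle x_q,1\rangle\ge\delta$. Then Lemma 8 applies.

Put $c^\pm_s=\overline{y^\pm(s)}/|S|$. Then $\sum|c_s^\pm|\le1$ and $\sum|c_s^\pm|^2=1/|S|$. At least $\frac14(R/D)^4$ quadruples satisfy
$$\Big|\sum_{s\in S}c_s^\pm\chi_\omega^\pm(s)\Big|\ge\delta^4/2\quad\text{for both signs.}$$

Let $a$ and $b$ be the $k$-fold Dirichlet convolution powers of $c^+$ and $c^-$. They are supported on $n\le Q^{15/2}$ and have $\ell^1$ norm at most $1$. By Cauchy–Schwarz, their squared $\ell^2$ norms are at most $\nu|S|^{-k}$. Theorem 3 gives
$$(R/D)^4(\delta^4/2)^{4k}\ll_\varepsilon Q^{15/2+\varepsilon}\nu|S|^{-k}.$$
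Take fourth roots. ∎

*Proof of Theorem 4.* Apply Proposition 9 with $k=\nu=1$ and $\delta=(\log N)^{-1/9}$. Here $\exp(256\delta^{-8})=Q^{o(1)}$ and $|S|^{1/4}\ge Q^{7/8+15\eta/8}$. Hence $R\le Q^{1-15\eta/8+o(1)}$. ∎

## 4. Proof of Theorem 2

From now on $q\in(Q,2Q]$ is prime and $\ell=\log Q$, so that $\log q=\ell+O(1)$. Write $\pi(x,\chi)=\sum_{p\le x}\chi(p)$. We may assume that $\eta<1/20$ and $B\ge3$.

We prove that, for some $c>0$, all but $O(Q^{1-c})$ of these primes satisfy
$$|\pi(x,\chi)|\le\ell^\eta\min\big\{x^{29/30}\ell^{1/16},\ x^{3/4}\ell^{1/2}\big\}\tag{13}$$
for all non-principal $\chi$ and all $2\le x\le\ell^B$. Since $B$ is arbitrary, this implies Theorem 2. It suffices to consider integers $x$. There are only $Q^{o(1)}$ of these, so we may treat each $x$ separately.

We use repeatedly that an integer has at most $k!\le\ell^k$ representations as an ordered product of $k\le\ell$ primes.

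**The second bound in (13).** This is classical, and it is trivial for $x\le\ell^2$. For larger $x$ take $k=\lceil2\ell/\log x\rceil$, so that $Q^2\le x^k\le Q^2x$. The large sieve gives
$$\sum_{q}\sum_{\chi\ne\chi_0}|\pi(x,\chi)|^{2k}\ll x^k(\ell x)^k.$$
So the number of characters violating the second bound is
$$\ll x^{k/2}\ell^{-2\eta k}\le Q^{1-4\eta/B+o(1)}.$$

**The first bound in (13).** This is trivial for $x\le\ell^{15/8}$, and it follows from the second bound for $x\ge\ell^3$. Assume that $\ell^{15/8}\le x\le\ell^3$.

*Quadratic characters.* Take $k=\lfloor\ell/(4\log x)\rfloor$. For non-square $n$, the function $d\mapsto(\frac nd)$ on odd $d$ is a non-principal character modulo $4n$, so its partial sums are $O(n)$. At most $(2kx)^k$ ordered $2k$-tuples of primes up to $x$ have square product. Therefore
$$\sum_{\substack{d\le2Q\\ d\text{ odd}}}\Big(\sum_{p\le x}\Big(\frac pd\Big)\Big)^{2k}\ll Q(2kx)^k+x^{4k}\ll Q(\ell x)^k.$$
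The number of $q$ whose quadratic character has $|\pi(x,\chi)|>x^{29/30}$ is thus
$$\ll Q(\ell x^{-14/15})^k\le Q\ell^{-3k/4}\le Q^{15/16+o(1)}.$$

*Characters of order greater than $2$.* Put
$$S=\{p\le x\},\qquad\delta=x^{-1/30}\ell^{1/16+\eta},\qquad k=\Big\lfloor\frac{15\ell}{2\log x}\Big\rfloor,\qquad\nu=\ell^k.$$
A character violating the first bound has $|\pi(x,\chi)|>\delta x\ge\delta|S|$. So we may assume that $\delta\le1$ and apply Proposition 9.

Since $\delta^{-8}\le x^{4/15}\ell^{-1/2}\le\ell^{3/10}$, the exponential factor there is $Q^{o(1)}$. Also, uniformly in $x$,
$$x^k=Q^{15/2+o(1)},\qquad2^k=Q^{o(1)},\qquad|S|^k=x^kQ^{o(1)}.$$
The last estimate follows from Chebyshev's bounds, because $k\log\log x=o(\ell)$. Hence the number of exceptional primes is at most
$$Q^{o(1)}\big(1+Q^{15/8}x^{-7k/60}\ell^{-4\eta k}\big)=Q^{o(1)}\big(1+Q\ell^{-4\eta k}\big)\le Q^{1-10\eta+o(1)}.$$
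In the last step we used $\ell^k\ge x^{k/3}$. This proves (13). ∎

## 5. Proof of Theorem 1

We use two standard facts.

First, fix $1/2\le\sigma_0<\sigma\le1$, and put $z=\ell^B$ with $B=2/(\sigma-\sigma_0)$. Suppose that $\chi$ is non-principal and that $L(s,\chi)$ has no zeros with $\operatorname{Re}s>\sigma_0$ and $|\operatorname{Im}s|\le z+3$. Then [GS, Lemma 2.1] gives
$$\log L(\sigma,\chi)=\sum_{2\le n\le z}\frac{\Lambda(n)\chi(n)}{n^\sigma\log n}+o(1).\tag{14}$$

Second, for $4/5\le\sigma_0\le1$ and $T\ge2$, the $L$-functions of the primitive characters of conductor at most $2Q$ have in total
$$\ll(Q^2T)^{2(1-\sigma_0)/\sigma_0}(\log QT)^{O(1)}$$
zeros with $\operatorname{Re}s\ge\sigma_0$ and $|\operatorname{Im}s|\le T$ [M1, Theorem 12.2].

For $\sigma>4/5$, choose $4/5<\sigma_0<\sigma$. Then $4(1-\sigma_0)/\sigma_0<1$. So (14) holds for every non-principal character, apart from those belonging to $O(Q^{1-c})$ moduli. Under GRH, (14) holds for all moduli and all $\sigma>1/2$, with $\sigma_0=1/2$. We discard the moduli for which (13) or (14) fails.

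**(a)** Fix a small $\theta>0$, and take $y=\ell^{15/8+\theta}$ and $\eta=\theta/60$. By (13) and partial summation,
$$\sum_{y<p\le z}\frac{\chi(p)}p\ll y^{-1/30}\ell^{1/16+\eta}=\ell^{-\theta/60}.$$
Hence (14) gives
$$L(1,\chi)=(1+o(1))\prod_{p\le y}\Big(1-\frac{\chi(p)}p\Big)^{-1}.$$
Take $\theta<\varepsilon$. Both bounds now follow from Mertens' formulas
$$\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}\sim e^\gamma\log y,\qquad\prod_{p\le y}\Big(1+\frac1p\Big)\sim\frac{6e^\gamma}{\pi^2}\log y.$$

**(b)** Higher prime powers contribute $O(1)$ to (14). Partial summation therefore gives
$$|\log L(\sigma,\chi)|\ll1+(\log z)\max_{2\le x\le z}x^{-\sigma}|\pi(x,\chi)|.$$
Write $x=\ell^A$. By (13) and the trivial bound, $x^{-\sigma}|\pi(x,\chi)|\le\ell^{f(A)+\eta}$, where
$$f(A)=\min\Big\{A,\ \frac{29A}{30}+\frac1{16},\ \frac{3A}4+\frac12\Big\}-\sigma A.$$
This function is concave and piecewise linear. Its first slope is positive and its last is negative, so its maximum is at one of its two vertices. The values there are
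$$f\Big(\frac{15}8\Big)=2-2\sigma-\frac{1-\sigma}8,\qquad f\Big(\frac{105}{52}\Big)=2-2\sigma-\frac{4\sigma-3}{208}.$$
Taking $\eta<\varepsilon$ proves (b).

**(c)** By (1), we may replace $3A/4+1/2$ by $A/2+1$ in the definition of $f$, at the cost of a constant factor. The last slope is now negative for every $\sigma>1/2$. The second vertex moves to $A=225/112$, where the value is $2-2\sigma-(2\sigma-1)/224$. ∎

## 6. Proof of Theorem 5

Write $K=K(\tau)$. The hypotheses give $K\to\infty$ and $K=o(\ell)$. Let $\mathbb P_q$ and $\mathbb E_q$ refer to a uniformly random character modulo $q$. Call a probability *negligible* if, for each fixed $C$, it is eventually at most $e^{-CK}$.

Fix $1/2<\sigma_0<\sigma$ and take $z$ as in (14). We use the zero-density theorem for a single modulus [M1, Theorem 12.1]. It shows that, for some $a>0$, all but $O(q^{1-a})$ characters satisfy the zero-free hypothesis of (14). So, outside a set of negligible probability,
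$$\log|L(\sigma,\chi)|=\sum_{p\le z}\frac{\operatorname{Re}\chi(p)}{p^\sigma}+O(1).\tag{15}$$

**Moments of all orders.** For an interval $I\subset[1,z]$ put
$$Y_I=\pm\sum_{p\in I}\frac{\operatorname{Re}\chi(p)}{p^\sigma},\qquad M_I=\sum_{p\in I}p^{-\sigma},\qquad V_I=\sum_{p\in I}p^{-2\sigma}.$$
Let $Z_I$ be the sum $Y_I$ with the $\chi(p)$ replaced by independent uniform points of the unit circle.

The power $Y_I^j$ is a combination of terms $\chi(m)\overline\chi(n)$, with $m,n\le z^j$ coprime to $q$. The absolute values of the coefficients sum to $M_I^j$. Such a term has mean $1_{m\equiv n\ (q)}$, while its counterpart in the model has mean $1_{m=n}$. A nonzero difference $m-n$ has at most $j$ prime factors exceeding $Q$. Therefore
$$\sum_{q}\big|\mathbb E_qY_I^j-\mathbb EZ_I^j\big|\le jM_I^j.$$
By Markov's inequality and a union bound, all but $O(z^2Q^{1/2})$ primes $q\in(Q,2Q]$ satisfy
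$$\big|\mathbb E_qY_I^j-\mathbb EZ_I^j\big|\le Q^{-1/2}(2M_I)^j\quad\text{for all }I\text{ and all }j\ge1.\tag{16}$$
The exceptions, as $Q$ runs over powers of $2$, form the sparse set in the theorem.

Put $y_0=(\tau\log\tau)^{1/(1-\sigma)}=K\log\tau$. For $w\ge1$, Chebyshev's bounds give
$$\sum_{p\le wy_0}p^{-\sigma}\ll w^{1-\sigma}\tau,\qquad\sum_{p>wy_0}p^{-2\sigma}\ll w^{1-2\sigma}\tau^2/K.\tag{17}$$
Choose $\lambda\to\infty$ with $\lambda K=o(\ell)$, and put $y=\lambda y_0$. Eventually $y<z$.

**The primes up to $y$.** Let $Y=Y_{[1,y]}$ and $r=uK/\tau$, where $u\ne0$ is a fixed real number. By (17), $|r|M_{[1,y]}=o(\ell)$. Summing (16) in the exponential series gives
$$\mathbb E_qe^{rY}=\prod_{p\le y}I_0(r/p^\sigma)+O(Q^{-1/3}),$$
and the product is at least $1$. Since $y/|r|^{1/\sigma}\to\infty$, the prime number theorem gives, as in the proof of [La, Proposition 3.2],
$$\sum_{p\le y}\log I_0(r/p^\sigma)\sim G\,\frac{|r|^{1/\sigma}}{\log|r|}\sim b|u|^{1/\sigma}K,\qquad b=\frac{(1-\sigma)G}\sigma.$$

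The function $b|u|^{1/\sigma}$ is differentiable on $\mathbb R$, and its Legendre transform is $A_1|v|^{1/(1-\sigma)}$. The Gärtner–Ellis theorem [DZ, Theorem 2.3.6] gives, for each fixed $v>0$,
$$\mathbb P_q(Y>v\tau)=\exp\big(-(A_1v^{1/(1-\sigma)}+o(1))K\big).\tag{18}$$

**The primes beyond $y$.** Fix $0<\theta<1/2$ and $C>0$. For each $i\ge1$ for which $I=(2^{i-1}y,2^iy]\cap[1,z]$ is nonempty, put
$$w=2^i\lambda\le z,\qquad t=\frac{\theta\tau}{2i^2},\qquad k=\Big\lceil\frac{CK}{\log w}\Big\rceil+1.$$
Eventually, uniformly in $i$, we have $k\le K$. By (17) we then also have $kV_I/t^2\le w^{1/2-\sigma}$ and $2M_I/t\le w$.

Comparison with Gaussian moments gives $\mathbb EZ_I^{2k}\le(kV_I)^k$. Hence, by (16),
$$\mathbb P_q(|Y_I|>t)\le w^{(1/2-\sigma)k}+Q^{-1/2}w^{2k}\le w^{1/2-\sigma}e^{-(\sigma-1/2)CK}+Q^{-1/2}z^4e^{2CK}.$$
Sum this over the $O(\log z)$ values of $i$. Since $C$ is arbitrary and $K=o(\ell)$, the probability that $|Y_{(y,z]}|>\theta\tau$ is negligible.

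Together with (15), this shows that $\mathbb P_q(\pm\log|L(\sigma,\chi)|>\tau)$ lies between $\mathbb P_q(Y>(1+2\theta)\tau)$ and $\mathbb P_q(Y>(1-2\theta)\tau)$, up to negligible errors. Apply (18) and let $\theta\to0$. ∎
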